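\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Hf}{\mathbb{H}^4}
\newcommand{\Ht}{\mathbb{H}^3}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Closed $4$-manifolds that are not pseudo-arithmetic]{From the snub dodecahedron to closed hyperbolic $4$-manifolds that are not pseudo-arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a cocompact lattice in $\Isom(\Hf)$ whose adjoint trace field is a sextic field that is not totally real. This answers, for closed manifolds, the question of Emery and Mila whether all hyperbolic manifolds of dimension at least $4$ are pseudo-arithmetic. The lattice is commensurable neither with a gluing of arithmetic pieces nor with a reflection group. It gives rise to at least $V^{cV}$ commensurability classes of such closed manifolds of volume at most $V$. The construction is explicit. Like Kerckhoff and Storm, we deform a symmetric configuration of walls so that all its right angles persist, and stop when the one remaining angle closes up.
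\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Closed hyperbolic $3$-manifolds can be produced by solving gluing equations, and the number fields that result are of many kinds. In dimension $4$ and higher such equations are overdetermined, and the known examples have come from three sources: arithmetic groups, reflection groups, and gluings of pieces of arithmetic manifolds along totally geodesic boundaries. The last method is due to Gromov and Piatetski-Shapiro \cite{GPS} and has several later variants \cite{Ag,BT,GL}.

Emery and Mila \cite{EM} found an algebraic feature common to these examples. They called a lattice \emph{pseudo-arithmetic} if its ambient algebraic group is obtained from that of an arithmetic lattice by a multiquadratic extension of scalars. They proved that all gluings of arithmetic pieces are pseudo-arithmetic, and asked whether every lattice in $\Isom(\mathbb{H}^n)$, $n\ge4$, has this property. Very recently Kolpakov \cite{Ko} gave a negative answer, using three of the Coxeter $4$-polytopes with seven facets classified by Ma and Zheng. His examples are reflection groups and they have cusps. To our knowledge the question has remained open for closed manifolds in every dimension $n\geq 4$.

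We settle the closed case in dimension $4$, by means of a lattice that comes from none of the three sources. Commensurability is always understood up to conjugation.

\begin{thm}\label{main}
For $q\in\{4,5\}$ let $w_q$ be the unique real solution of
\[ w(w-2)^2=4\cos^2(\pi/q). \]
There are lattices $\Gamma_4,\Gamma_5<\Isom(\Hf)$ with the following properties.
\begin{enumerate}
\item\label{m1} The lattice $\Gamma_5$ is cocompact, and $\Gamma_4$ is not.
\item\label{m2} The adjoint trace field of $\Gamma_q$ is $\Q(w_q)$. It has degree $3$ if $q=4$ and degree $6$ if $q=5$, and it is not totally real.
\item\label{m3} The lattice $\Gamma_q$ is not pseudo-arithmetic. In particular, it is not commensurable with a gluing of arithmetic pieces.
\item\label{m4} The lattice $\Gamma_q$ is not commensurable with a reflection group.
\item\label{m5} Every manifold finitely covering $\Hf/\Gamma_q$ contains an embedded closed totally geodesic $3$-manifold which is arithmetic but not of simplest type.
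\end{enumerate}
\end{thm}

The number of hyperbolic $4$-manifolds of volume at most $V$ is bounded by $V^{CV}$ for large $V$ \cite{BGLM}. Gelander and Levit \cite{GL} showed that gluings of arithmetic pieces attain this type of growth, even up to commensurability. The manifolds that are not pseudo-arithmetic attain it too.

\begin{thm}\label{count}
There is $c>0$ such that, for all large $V$, there are at least $V^{cV}$ pairwise incommensurable closed orientable hyperbolic $4$-manifolds of volume at most $V$ whose adjoint trace fields contain $w_5$. None of them is pseudo-arithmetic, and none is commensurable with a reflection group.
\end{thm}

The method resembles that of Kerckhoff and Storm \cite{KS}. After removing two walls of the ideal $24$-cell, they imposed enough symmetry to reduce an overdetermined system to a single parameter. Along the resulting path all the right angles survive and one new angle varies. Discrete groups appear when that angle is a submultiple of $2\pi$. Martelli and Riolo \cite{MRi} later used this path to deform finite volume cone manifolds.

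We use a similar mechanism with a different configuration. Above a regular tetrahedron, octahedron or icosahedron in $\Ht$ we place a symmetric roof of orthogonal walls in $\Hf$. The resulting blocks fit together for every value of the edge length, and only the angle around an edge varies. The new point is that we arrange blocks of \emph{two different shapes} around each edge, four of one and one of the other. Their angles add up to $2\pi$, although neither is a rational multiple of $\pi$. This condition is the cubic of Theorem \ref{main}.

Some ingredients are older. Roofs over the regular honeycombs of $\Ht$ give the Coxeter prisms which go back to Makarov; see \cite{Vin85}. The $3$-dimensional groups that we put under the roof are two-generator groups of the kind studied in \cite{HMV,GMMR}, and we claim no novelty for them. The use of one marked piece to separate commensurability classes is taken from \cite{GL}.

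Section \ref{prelim} collects background. The blocks are built in Section \ref{blocks} and the edge length is chosen in Section \ref{parameter}. Part (\ref{m1}) of Theorem \ref{main} is proved in Section \ref{lattices}, and the other parts in Section \ref{arith}. In Section \ref{removing} we remove some walls from the cocompact example and close it up again in many ways, which proves Theorem \ref{count}. No computer calculation is used. The construction is particular to dimension $4$, and we leave open the question of Emery and Mila for $n\geq5$.

\section{Preliminaries}\label{prelim}

\subsection{Walls and balls}

Write Minkowski space as an orthogonal sum $\R^{3,1}\oplus\R e$ with $\langle e,e\rangle=1$. The hyperboloid $\Ht\subset\R^{3,1}$ is then a hyperplane of $\Hf$, which we call the \emph{base}. Isometries of $\Ht$ are extended to $\Hf$ by fixing $e$. Each point of $\Hf$ is a positive multiple of a unique vector $y+he$ with $y\in\Ht$ and $|h|<1$, and we denote it by $(y,h)$. The points $(y,1)$ form an open hemisphere at infinity.

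To an open ball $B=B(p,t)\subset\Ht$ we associate the vector
\[ n_B=p+(\cosh t)\,e,\qquad \langle n_B,n_B\rangle=\sinh^2t. \]
The hyperplane orthogonal to $n_B$ is the \emph{wall} of $B$. The half-space $\langle\,\cdot\,,n_B\rangle\le0$ is given by $h\le h_B(y)$, where
\[ h_B(y)=\frac{\cosh d(y,p)}{\cosh t}. \]
Thus $h_B>0$ everywhere, and $h_B(y)<1$ exactly when $y\in B$. The walls of $B(p,t)$ and $B(p',t')$ are orthogonal exactly when
\begin{equation}\label{orth}
\cosh d(p,p')=\cosh t\,\cosh t'.
\end{equation}

\subsection{Polyhedra and discrete groups}\label{poly}

A \emph{right-angled polyhedron} is a closed connected set $P\subset\Hf$ which, near each of its points, is an intersection of half-spaces with pairwise orthogonal boundaries. Such a set is locally convex, hence convex. Its facets form a locally finite family, which may be infinite.

We use the following standard facts \cite{Vin85}. The group $W(P)$ generated by reflections in the facets is discrete, has $P$ as a fundamental domain, and is a right-angled Coxeter group on these generators. Disjoint facets lie in disjoint hyperplanes. If $U$ is generated by the reflections in some of the facets, then $U\cdot P$ is again a right-angled polyhedron. Finally, if a discrete group $S$ preserves $P$, then $W(P)$ and $S$ generate a discrete group $W(P)\rtimes S$ with quotient space $P/S$.

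We also need Poincar\'e's theorem in the following form \cite{EP}. Let the faces of a compact convex polyhedron $D\subset\Ht$ be paired by orientation preserving isometries, where a face may be paired with itself by a half-turn. Follow an oriented edge, together with a face containing it, through the pairings until both return. Suppose that in each such cycle the dihedral angles encountered add up to $2\pi/m$ for some integer $m\geq 1$. Then the pairings generate a discrete group with fundamental domain $D$, and the composition of the pairings along the cycle is a rotation through $2\pi/m$.

\subsection{Trace fields}\label{fields}

The \emph{adjoint trace field} of a lattice $\Gamma<\Isom(\Hf)$ is
\[ k(\Gamma)=\Q(\tr\Ad\gamma:\gamma\in\Gamma). \]
It is a commensurability invariant \cite{Vin71}, and it is the field over which the ambient group of $\Gamma$ is defined. We need only one consequence of the definition in \cite{EM}: if $\Gamma$ is pseudo-arithmetic, and in particular if it is arithmetic, then
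\begin{equation}\label{pseudo}
k(\Gamma)=F(\sqrt{a_1},\dots,\sqrt{a_j})\quad\text{with $F$ a totally real number field and } a_i\in F.
\end{equation}

Let $\gamma$ be the product of the reflections in two unit vectors $n,n'$. Its eigenvalues are $\lambda,\lambda^{-1},1,1,1$, where $\lambda+\lambda^{-1}=4\langle n,n'\rangle^2-2$. The adjoint representation is the second exterior power of the standard one, so
\begin{equation}\label{trace}
\tr\Ad\gamma=4+3(\lambda+\lambda^{-1})=12\langle n,n'\rangle^2-2.
\end{equation}

By a theorem of Margulis \cite{Ma}, the commensurator of a non-arithmetic lattice $\Gamma$ is itself a lattice. It contains every lattice that shares a finite index subgroup with $\Gamma$.

For a lattice $G<\mathrm{PSL}_2(\mathbb C)$, the \emph{invariant trace field} is $\Q(\tr^2g:g\in G)$. It does not change on passing to a finite index subgroup \cite[Ch.~3]{MR}. Conjugating $G$ by an orientation reversing isometry replaces this field by its complex conjugate.

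\section{A family of right-angled blocks}\label{blocks}

Fix any $\ell>0$ and define $r>0$ by
\begin{equation}\label{radius}
\cosh^2r=\cosh\ell,\qquad\text{equivalently}\qquad \sinh r=\sqrt2\,\sinh(\ell/2).
\end{equation}
By \eqref{orth}, two balls of radius $r$ whose centers are at distance $\ell$ have orthogonal walls.

Let $C\subset\Ht$ be a regular tetrahedron, octahedron or icosahedron with edge length $\ell$, center $o$ and circumradius $R$. If an edge subtends the angle $\gamma$ at $o$, then $\sinh(\ell/2)=\sinh R\,\sin(\gamma/2)$. In the three cases $\cos\gamma$ is $-1/3$, $0$ and $1/\sqrt5$. Comparing with \eqref{radius} gives, respectively,
\[ R<r,\qquad R=r,\qquad R>r. \]
The same formula with $\gamma=2\pi/3$ shows that the circumradius $R_0$ of a face is smaller than $r$.

The \emph{balls of $C$} are the balls $B(v,r)$ centered at its vertices, together with one more when $C$ is an icosahedron. This \emph{central ball} is $B(o,s)$, where $\cosh s=\cosh R/\cosh r$. Its wall is orthogonal to the twelve vertex walls. The inradius $R_1$ of $C$ satisfies $\cosh R_1=\cosh R/\cosh R_0$, so $s<R_1$. Hence the closure of the central ball lies in the interior of $C$.

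For $y\in C$ let $f_C(y)$ be the minimum of $h_B(y)$ over the balls of $C$. A ball attaining the minimum is \emph{active} at $y$. The \emph{block} over $C$ is
\[ \{(y,h)\in\Hf : y\in C,\ 0\le h\le f_C(y)\}. \]
Its relevant properties do not depend on $\ell$.

\begin{prop}\label{block}
For every $\ell>0$ and $y\in C$ the following hold.
\begin{enumerate}
\item\label{b1} We have $f_C(y)<1$, except that $f_C(o)=1$ when $C$ is an octahedron.
\item\label{b2} If $f_C(y)<1$, the balls active at $y$ have pairwise orthogonal walls.
\item\label{b3} If $y$ lies in a face of $C$, the active balls are those centered at the vertices of that face which are nearest to $y$.
\item\label{b4} If $C$ is an icosahedron, the central wall meets the block in a compact regular right-angled dodecahedron, which lies over the interior of $C$.
\end{enumerate}
\end{prop}

\begin{proof}
For $y\ne o$, the distance from $y$ to a vertex $v$ increases with the angle $\angle yov$. So $v$ is a nearest vertex exactly on the cone from $o$ over the closed star of $v$ in the barycentric subdivision of $\partial C$. This star meets only the faces containing $v$. Its points are within distance $R_0$ of $v$, so it lies in $B(v,r)$. Since $\partial C$ misses the central ball, (\ref{b3}) follows.

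The stars of two vertices meet only if the vertices are joined by an edge. This gives (\ref{b2}) for $y\neq o$. It also holds at the center of a tetrahedron, all of whose vertices are adjacent, and at the center of an icosahedron, where only the central ball is active.

For (\ref{b1}), take $y\neq o$. Let $v$ be a nearest vertex, and let $y'$ be the point where the ray from $o$ through $y$ meets $\partial C$. Then $y'\in B(v,r)$. For the tetrahedron and the octahedron, $o$ lies in the closure of $B(v,r)$, so $y\in B(v,r)$ by convexity. In these two cases $f_C(o)=\cosh R/\cosh r$, which is as claimed.

For the icosahedron we may assume that $y$ is not in the central ball. Let $p$ be the point of the same ray at distance $s$ from $o$. It suffices to show that $p\in B(v,r)$. By the law of cosines and the definition of $s$, this holds exactly when
\[ \cos\angle pov>\tanh s/\tanh R. \]
The law of cosines for an edge reads
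\[ \cosh^2R-\sinh^2R\,\cos\gamma=\cosh\ell=\cosh^2R/\cosh^2s, \]
so $(\tanh s/\tanh R)^2=\cos\gamma=1/\sqrt5<1/2$. The angle $\angle pov$ is at most the angle between a vertex and the center of an adjacent face. That angle has squared cosine $(5+2\sqrt5)/15>1/2$, which proves (\ref{b1}).

Finally, the central wall lies over the central ball. Its intersection with the block is therefore cut out by the twelve vertex half-spaces. This intersection has the full symmetry of $C$, contains the point above $o$ in its interior, and is compact by (\ref{b1}). It is a regular dodecahedron, and it is right-angled by (\ref{b2}).
\end{proof}

By (\ref{b3}), two blocks with the same $\ell$ agree over a common face. Any gluing pattern of regular cells thus gives a one-parameter family of $4$-dimensional structures, whose only possible singularities lie over the edges of the cells. We now look for a pattern in which a single equation removes them all.

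\section{Choosing the parameter}\label{parameter}

\subsection{The angle equation}

Fix $q\in\{4,5\}$. Let $T$ be the regular tetrahedron of edge length $\ell$. Let $Q$ be the regular octahedron (if $q=4$) or icosahedron (if $q=5$) with the same edge length. Denote their dihedral angles by $\alpha$ and $\beta$. The angle $\varphi$ of a triangular face satisfies $\cos\varphi=\cosh\ell/(1+\cosh\ell)$. The vertex links are regular spherical polygons of side $\varphi$, so
\begin{equation}\label{dihedral}
\sin\frac\alpha2=\frac{1}{2\cos(\varphi/2)},\qquad
\sin\frac\beta2=\frac{\cos(\pi/q)}{\cos(\varphi/2)}.
\end{equation}
As $\ell\to\infty$ the sum $4\alpha+\beta$ tends to $7\pi/3-2\pi/q<2\pi$. As $\ell\to0$ the angles tend to their Euclidean values, which exceed $70^\circ$ and $109^\circ$. Hence there is an $\ell$ for which
\begin{equation}\label{angle}
4\alpha+\beta=2\pi,
\end{equation}
and we fix it from now on.

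Equation \eqref{angle} gives $\sin(\beta/2)=\sin2\alpha$. Dividing by $\sin(\alpha/2)$ and using \eqref{dihedral}, we find $2\cos(\pi/q)=4\cos(\alpha/2)\cos\alpha$. Put $w=4\cos^2(\alpha/2)$ and $\kappa=4\cos^2(\pi/q)$. Then $2\cos\alpha=w-2$ and $\cos\varphi=(w-2)/(4-w)$, so that
\begin{equation}\label{cubic}
w(w-2)^2=\kappa,\qquad \cosh\ell=\frac{w-2}{6-2w}.
\end{equation}
Let $K=\Q(w)=\Q(\cosh\ell)$. This field contains $\kappa$, which is $2$ or $(3+\sqrt5)/2$.

\begin{lem}\label{field}
The cubic $X(X-2)^2-\kappa$ is irreducible over $\Q(\kappa)$, and $w$ is its only real root. The field $K$ has degree $3$ if $q=4$ and degree $6$ if $q=5$, and has exactly one complex place. No field of the form \eqref{pseudo} contains $K$.
\end{lem}

\begin{proof}
For $q=4$ the cubic is Eisenstein at $2$. For $q=5$, a root in $\Q(\sqrt5)$ would lie in the ring of integers $\Z[\kappa]$. Modulo $2$ this ring is the field with four elements, the equation becomes $X^3=\kappa$, and $\kappa\ne0,1$. There is no solution, so the cubic is irreducible.

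The critical values of $X(X-2)^2$ are $0$ and $32/27$. On $\R$ it therefore takes each of the values $2$ and $(3+\sqrt5)/2$ once, and the value $(3-\sqrt5)/2$ three times. This gives the statements about roots and places.

Suppose that $w$ lies in a field of the form \eqref{pseudo}. We may enlarge $F$ to contain $\kappa$, keeping it totally real. The degree of $w$ over $F$ is a power of $2$, so the cubic is reducible over $F$ and has a root in $F$. But each root is conjugate to a non-real one, a contradiction.
\end{proof}

\subsection{The snub honeycomb}

We next show that copies of $T$ and $Q$ tile $\Ht$. Let $o$ be the center of $Q$, and attach $T$ to the outside of a face of $Q$. Let $a$ be the apex of $T$, let $bc$ be an edge of the common face, and let $m$ be the center of that face. The segment $oa$ passes through $m$. Thus the tetrahedron $D=oabc$ is the union of $ombc\subset Q$ and $ambc\subset T$. Its dihedral angles are as follows.
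\[
\begin{array}{c|cccc}
\text{edge}& oa & ob,\ oc & ab,\ ac & bc\\ \hline
\text{angle}& 2\pi/3 & \pi/q & \alpha/2 & \alpha+\beta/2
\end{array}
\]

We pair the faces of $D$ by three rotations. The rotation $\rho$ of order $3$ about $oa$ takes $oab$ to $oac$. The half-turn $\sigma$ fixes $o$ and exchanges $b$ and $c$, pairing $obc$ with itself. The half-turn $\tau$ fixes $c$ and exchanges $a$ and $b$, pairing $abc$ with itself. It exists because $abc$ is equilateral.

There are three edge cycles. The edge $oa$ forms a cycle with angle $2\pi/3$. The edges $ob$ and $oc$ form a cycle with total angle $2\pi/q$ and cycle transformation $\sigma\rho$. The remaining cycle, written with oriented edges, is
\begin{equation}\label{cycle}
bc\xrightarrow{\ \sigma\ }cb\xrightarrow{\ \tau\ }ca\xrightarrow{\rho^{-1}}ba
\xrightarrow{\ \tau\ }ab\xrightarrow{\ \rho\ }ac\xrightarrow{\ \tau\ }bc.
\end{equation}
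Its total angle is $2(\alpha+\beta/2)+4(\alpha/2)=2\pi$. By Poincar\'e's theorem, $G=\langle\rho,\sigma,\tau\rangle$ is a cocompact lattice with fundamental domain $D$, and
\begin{equation}\label{relation}
\sigma=\tau\rho\tau\rho^{-1}\tau.
\end{equation}

The subgroup $\langle\rho,\sigma\rangle$ is the rotation group of $Q$. Its translates of $D$ make up $Q$ together with a regular tetrahedron on each face. Hence the $G$-translates of $Q$ and $T$ tile $\Ht$, and we call them \emph{cells}. Each face of $Q$ is a face of one of the attached tetrahedra. The other faces of these tetrahedra are translates of $abc$, which is a common face of $T$ and $\tau T$. The cells around an edge can be read from \eqref{cycle}. This establishes the following.

\begin{prop}\label{honeycomb}
The cocompact lattice $G$ preserves a tiling of $\Ht$ by copies of $T$ and $Q$, in which every face of a cell is a face of exactly one other cell. Every edge is surrounded by four copies of $T$ and one copy of $Q$.
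\end{prop}

The link of a vertex is thus a snub cube or a snub dodecahedron, which explains our title.

\section{Lattices in the family}\label{lattices}

Let $P\subset\Hf$ be the union of the blocks over all the cells. We check that it is a right-angled polyhedron.

Fix $y\in\Ht$. Any two cells containing $y$ are joined by a chain of cells in which consecutive ones share a face containing $y$. (Follow a generic path in a small ball about $y$.) By Proposition \ref{block}(\ref{b3}), the value $f_C(y)$ and the set $A(y)$ of active balls are the same for all cells $C$ containing $y$. The functions $f_C$ therefore define a continuous positive function $f$ on $\Ht$, and
\[ P=\{(y,h)\in\Hf : 0\le h\le f(y)\}. \]
This set is closed and connected. A ball which is inactive at $y$ stays inactive nearby, so near $y$ we have $f=\min_{B\in A(y)}h_B$. If $f(y)<1$, it follows that near $(y,f(y))$ the set $P$ is the intersection of the half-spaces of the balls in $A(y)$. Their walls are pairwise orthogonal by Proposition \ref{block}(\ref{b2}). Near a point of the base, $P$ is a single half-space.

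So $P$ is a right-angled polyhedron, and it is invariant under $G$. Its facets are the whole base, one facet for each vertex of the tiling and, if $q=5$, one dodecahedron for each icosahedral cell. The base meets no other facet, and the dodecahedra are pairwise disjoint. We define
\[ \Gamma_q=W(P)\rtimes G. \]
This group is discrete, and the part of $P$ lying over $D$ is a fundamental domain. By Proposition \ref{block}(\ref{b1}), this domain is compact when $q=5$. When $q=4$ it is a union of two finite-sided convex polyhedra and reaches infinity only at the point $(o,1)$, so it is noncompact of finite volume. We have obtained part (\ref{m1}) of Theorem \ref{main}.

\begin{prop}
The group $\Gamma_5$ is a cocompact lattice in $\Isom(\Hf)$, and $\Gamma_4$ is a non-uniform lattice.
\end{prop}

In what follows, $\mu_0$ denotes the reflection in the base, and $\mu_1$ the reflection in the wall of $B(a,r)$.

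\section{Arithmetic properties}\label{arith}

\subsection{The adjoint trace field}

The unit normals of the mirrors of $\mu_0$ and $\mu_1$ have inner product $\coth r$. By \eqref{trace} and \eqref{radius},
\begin{equation}\label{witness}
\tr\Ad(\mu_0\mu_1)=\frac{12\cosh\ell}{\cosh\ell-1}-2.
\end{equation}
This number generates $K$, so $K\subset k(\Gamma_q)$.

For the reverse inclusion, let $L_C\subset\R^{3,1}$ be the $K$-span of the vertices of a cell $C$. Two vertices of $C$ satisfy $-\langle v,v'\rangle=1+\lambda^2(\cosh\ell-1)$, where $\lambda$ is the distance between the corresponding vertices of the Euclidean solid with unit edges. Here $\lambda^2\in\Q(\kappa)$. Thus the Gram matrix of the vertices has entries in $K$, and $L_C$ is $4$-dimensional over $K$.

Two tetrahedra with a common face have the same span, since the reflection in that face is defined over $K$. Going around the edge $bc$ through its four tetrahedra, we see that $L_T$ contains the vertices of both faces of $Q$ at $bc$. Hence $L_Q=L_T=L_{\tau T}$, and this space $L$ is preserved by $\rho$, $\sigma$ and $\tau$.

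Put $e'=(\cosh r)e$, so that $\langle e',e'\rangle=\cosh\ell\in K$. The space $L\oplus Ke'$ contains the normal $e'$ of the base and the normals $v+e'$ of the vertex walls. It also contains a normal of each central wall, because that normal is determined up to scale by its orthogonality to twelve of the vectors $v+e'$. So $\Gamma_q$ preserves $L\oplus Ke'$, and all its adjoint traces lie in $K$. Together with Lemma \ref{field}, this gives parts (\ref{m2}) and (\ref{m3}) of Theorem \ref{main}.

\begin{prop}
The adjoint trace field of $\Gamma_q$ is $K$, and $\Gamma_q$ is not pseudo-arithmetic.
\end{prop}

\subsection{The group of the base}

By \eqref{relation}, the group $G$ is generated by $\rho$ and $\tau$. Lift them to $\mathrm{SL}_2(\mathbb C)$ with $\tr\rho=1$ and $\tr\tau=0$. Put $A=\tau\rho$, $B=\tau\rho^{-1}$ and $z=\tr A$. The identity $\tr XY+\tr X^{-1}Y=\tr X\tr Y$ gives
\[ \tr B=-z,\qquad \tr AB=1-z^2,\qquad \tr ABA=2z-z^3. \]
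The matrix $ABA$ represents $\sigma\rho$, which is a rotation through $2\pi/q$. Therefore
\[ z^2(z^2-2)^2=\kappa. \]
In other words, $w'=z^2$ is a root of the same cubic as $w$.

The trace of any word in $\rho$ and $\tau$ is an integer polynomial in $z$. Changing the sign of the lift of $\tau$ shows that this polynomial is even or odd. So all traces are algebraic integers, and the invariant trace field of $G$ is $\Q(w')$. This field is not real, since $G$ is a lattice \cite[Ch.~3]{MR}. Hence $w'$ is one of the two non-real roots.

\begin{prop}\label{chiral}
The lattice $G$ is arithmetic, and no orientation reversing isometry of $\Ht$ commensurates it.
\end{prop}

\begin{proof}
If an orientation reversing isometry commensurated $G$, then $\Q(w')$ would contain $\overline{w'}$, and hence also $w=4-w'-\overline{w'}$. The fields $\Q(w)$ and $\Q(w')$ have the same degree, so they would be equal. This is impossible, as only one of them is real.

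A lattice in $\mathrm{PSL}_2(\mathbb C)$ is arithmetic if its traces are algebraic integers, its invariant trace field has exactly one complex place, and its invariant quaternion algebra is ramified at all real places \cite[Thm.~8.3.2]{MR}. The first condition was seen above, and the second follows from Lemma \ref{field}. For the third, the rotation group of $Q$ contains the alternating group $A_4$, which is generated by squares. Lifts of two distinct involutions of $A_4$ anticommute and have square $-1$. The invariant quaternion algebra is therefore $(-1,-1)$ over $\Q(w')$, which is ramified at every real place.
\end{proof}

An arithmetic lattice of simplest type is defined by a quadratic form, and so is commensurated by reflections. Thus $G$ is not of simplest type. Moreover, the whole base is a single facet of $P$, so no other hyperplane of the tiling of $\Hf$ by copies of $P$ crosses it. Its $\Gamma_q$-translates are therefore disjoint or equal. This proves part (\ref{m5}) of Theorem \ref{main}.

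\subsection{Reflection groups}

Part (\ref{m4}) is a case of the next statement, which we will use again in Section \ref{removing}.

\begin{prop}\label{general}
Let $\Gamma<\Isom(\Hf)$ be a lattice containing $\mu_0$, $\mu_1$ and a finite index subgroup of $G$. Then $K\subset k(\Gamma)$, and $\Gamma$ is neither pseudo-arithmetic nor commensurable with a reflection group.
\end{prop}

\begin{proof}
The first two claims follow from \eqref{witness} and Lemma \ref{field}. In particular $\Gamma$ is not arithmetic, so its commensurator $\Lambda$ is a lattice.

Suppose that $\Gamma$ is commensurable with a reflection group. Then the subgroup generated by all the reflections of $\Lambda$ is a lattice. One of its chambers is a finite volume Coxeter polyhedron with a facet in the base. The stabilizer of an interior point of an edge of this facet is a finite Coxeter group of rank $3$ containing $\mu_0$.

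In such a group every reflection commutes with some other reflection. Indeed, this is clear if the diagram is disconnected. Otherwise the type is $A_3$, $B_3$ or $H_3$, the two end generators commute, and every reflection is conjugate to one of them.

So $\Lambda$ contains a reflection in a hyperplane orthogonal to the base. The stabilizer of the base in $\Lambda$ then acts on $\Ht$ as a lattice which shares a finite index subgroup with $G$ and contains a reflection. This contradicts Proposition \ref{chiral}.
\end{proof}

\section{Removing the dodecahedral walls}\label{removing}

From now on $q=5$. Since $G$ is infinite and residually finite, it has a finite index subgroup $G_1$ with at least four orbits on the dodecahedral facets of $P$. Color three of these orbits $1$, $2$ and $3$, and fix a dodecahedral facet $J$ in a fourth orbit.

Let $U$ be generated by the reflections in the colored facets. These facets are disjoint, so $U$ is a free product of groups of order $2$. The union $\widehat P=U\cdot P$ is a right-angled polyhedron from which the colored walls have disappeared. The group $\Sigma=U\rtimes G_1$ acts cocompactly on it. Sending each generator of $U$ to its color, and $G_1$ to the identity, defines a surjection
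\[ \psi:\Sigma\longrightarrow\Phi=\Z/2*\Z/2*\Z/2. \]
The $\Sigma$-translates of $J$ are pairwise disjoint facets of $\widehat P$, and each lies in just one of the copies of $P$. Hence the stabilizer of $J$ in $\Sigma$ is contained in $G_1\subset\ker\psi$.

By Proposition \ref{block}(\ref{b4}), there is a unique regular right-angled $120$-cell $Z$ which has $J$ as a facet and lies on the other side of $J$ from $P$. For a finite index subgroup $H<\Phi$ we put
\[ \Sigma_H=\psi^{-1}(H),\qquad P_H=\widehat P\cup\Sigma_H\cdot Z. \]
The added $120$-cells lie beyond disjoint facets of $\widehat P$, hence in disjoint half-spaces. Along each face of a facet where a $120$-cell is attached, two right angles add up to $\pi$. So $P_H$ is a right-angled polyhedron, and
\[ \Gamma(H)=W(P_H)\rtimes\Sigma_H \]
is a cocompact lattice. Its covolume is at most $c_1[\Phi:H]$, with $c_1$ independent of $H$.

Every $\Gamma(H)$ contains the finitely generated group $\Delta=\langle G_1,\mu_0,\mu_1\rangle$. Thus Proposition \ref{general} applies to $\Gamma(H)$, and its commensurator $\Lambda(H)$ is a non-arithmetic lattice.

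\begin{lem}\label{distinct}
If $H\ne H'$, then $\Lambda(H)\ne\Lambda(H')$.
\end{lem}

\begin{proof}
After exchanging $H$ and $H'$ if necessary, choose $g\in\Sigma_H\setminus\Sigma_{H'}$. The facet $gJ$ is not in $\Sigma_{H'}\cdot J$, because the stabilizer of $J$ lies in $\ker\psi$. So $gJ$ is a facet of $P_{H'}$, and the reflection in it belongs to $\Gamma(H')$. The reflections in the other $119$ facets of $gZ$ belong to $\Gamma(H)$. A common commensurator would therefore contain the reflection group of the right-angled $120$-cell. That group is an arithmetic lattice \cite{Vin85}, a contradiction.
\end{proof}

Distinct commensurators may still be conjugate. The next lemma limits how often this happens.

\begin{lem}\label{zass}
There is a neighborhood $O$ of the identity in $\Isom(\Hf)$ such that $\langle\Delta,u\Delta u^{-1}\rangle$ is not discrete for any $u\in O\setminus\{1\}$.
\end{lem}

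\begin{proof}
By Borel density, the centralizer of $G_1$ in $\Isom(\Hf)$ is $\{1,\mu_0\}$. For the same reason, the only proper nonzero $G_1$-invariant subspaces of $\mathfrak{so}(4,1)$ are $\mathfrak{so}(3,1)$ and its orthogonal complement. The reflection $\mu_1$ does not preserve the base. It follows that $\Delta$ has trivial centralizer and acts irreducibly on $\mathfrak{so}(4,1)$.

Suppose that $u_i\to1$, that $u_i\neq1$, and that each $\langle\Delta,u_i\Delta u_i^{-1}\rangle$ is discrete. After passing to a subsequence, some generator $\delta$ of $\Delta$ commutes with no $u_i$. Write
\[ x_i=\delta^{-1}u_i\delta u_i^{-1}=\exp(t_iX_i), \]
where $t_i>0$, $t_i\to0$, and, after a further subsequence, $X_i\to X\neq 0$.

Zassenhaus's theorem \cite[Thm.~8.16]{Ra} provides a neighborhood of the identity whose intersection with any discrete subgroup lies in a connected nilpotent subgroup. Such a subgroup has class at most $10=\dim\mathfrak{so}(4,1)$. So for any $\delta_1,\dots,\delta_{11}\in\Delta$, the iterated commutator of the elements $\delta_jx_i\delta_j^{-1}$ is trivial for large $i$. Divide its logarithm by $t_i^{11}$ and pass to the limit. We find that the iterated bracket of the vectors $\Ad(\delta_j)X$ vanishes. Since $\Ad(\Delta)X$ spans $\mathfrak{so}(4,1)$, this Lie algebra would be nilpotent, which is false.
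\end{proof}

Suppose now that $H_1,\dots,H_m$ are distinct subgroups of index $2N$ whose lattices $\Gamma(H_i)$ are all commensurable. Then $\Lambda(H_i)=g_i\Lambda g_i^{-1}$ for one lattice $\Lambda$, whose covolume is at most $2c_1N$. Choose an open neighborhood $O'$ of the identity with $O'O'^{-1}\subset O$.

We claim that the sets $g_i^{-1}O'$ embed disjointly in $\Lambda\backslash\Isom(\Hf)$. Suppose that $\lambda g_i^{-1}u_1=g_j^{-1}u_2$ with $\lambda\in\Lambda$ and $u_1,u_2\in O'$. The element $u=u_2u_1^{-1}=g_j\lambda g_i^{-1}$ lies in $O$ and conjugates $\Lambda(H_i)$ to $\Lambda(H_j)$. Thus $\Lambda(H_j)$ contains both $\Delta$ and $u\Delta u^{-1}$, and $u=1$ by Lemma \ref{zass}. Lemma \ref{distinct} then gives $i=j$, and so $\lambda=1$. This proves the claim. Comparing Haar measures, we obtain
\begin{equation}\label{mult}
m\le c_2N
\end{equation}
for a constant $c_2$ independent of $N$ and of the $H_i$.

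\begin{proof}[Proof of Theorem \ref{count}]
The group $\Phi$ has a free subgroup of rank $2$ and index $2$. Let one free generator act on $\Z/N$ by adding $1$, and the other by an arbitrary permutation. The stabilizers of $0$ are $N!$ distinct subgroups of index $2N$ in $\Phi$. By \eqref{mult}, the corresponding lattices $\Gamma(H)$ represent at least $(N-1)!/c_2$ commensurability classes.

All these lattices lie in the finitely generated linear group $\langle\Gamma_5,W(Z)\rangle$. By Selberg's lemma, this group has a torsion-free orientation preserving subgroup of some finite index $c_3$. Intersecting it with each $\Gamma(H)$ gives closed orientable manifolds of volume at most $2c_1c_3N$. They have the required properties by Proposition \ref{general}. Taking $N=\lfloor V/(2c_1c_3)\rfloor$ and applying Stirling's formula gives at least $V^{cV}$ commensurability classes for large $V$.
\end{proof}

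\end{document}
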